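# Minimizing the Gap in Graphical Allocation: Foresight Is Worth Only a Constant Factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** In graphical allocation, balls arrive at uniformly random edges of a graph, and each must be placed on an endpoint of its edge. For $k$-edge-connected $d$-regular graphs on $n$ vertices, Bansal and Feldheim kept the gap between the largest and smallest loads at $O((d/k)\log^4 n\log\log n)$ and proved a lower bound of $\Omega(d/k+\log n)$. We determine the optimal worst-case gap for $d\le n^{1-\Omega(1)}$: it is $\Theta((d/k)\log^{3/2}n)$. In particular, the optimal gap on the cycle is $\Theta(\log^{3/2}n)$. The upper bound is attained at every time by an explicit online strategy. The lower bound holds on average over time, even when all arrivals are known in advance. The analysis of the strategy bounds the "prediction power" of an auxiliary control problem whose stages are spatial scales.

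## 1 Introduction

Giving each job a choice between two servers is a basic tool of load balancing. When locality restricts the available pairs, the servers become the vertices of a graph and the jobs arrive at its edges [KP06, PTW15]. We ask how well the loads can be balanced over an arbitrarily long run.

The standard strategy picks the less loaded endpoint. It keeps the gap logarithmic on expanders [PTW15]. On the cycle, however, its gap is conjectured to be polynomial in $n$ (see [ANS22, BF22]).

Strategies that look beyond the two endpoints do much better. Bansal and Feldheim [BF22] achieve a gap of $O((d/k)\log^4 n\log\log n)$ on every $k$-edge-connected $d$-regular graph, and show that $\Omega(d/k+\log n)$ is unavoidable. This leaves the power of the logarithm undetermined, even on the cycle.

We show that the power is $3/2$. Our analysis has a parallel in the work of Lin, Yeh, Chen and Wierman [LYCW25] on predictions in control, whose notion of prediction power we borrow. They express the value of information as a sum over stages of a curvature times a conditional covariance, and they track the curvature through a Bellman recursion of infimal convolutions. We consider a fictitious controller that searches for a badly loaded arc, one spatial scale per stage. The value of that search is our potential function. The damage done by a random ball is then the value, to the searcher, of being told where the ball lands.

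**Contributions.** We give a simple rule for the cycle (Definition 3.1) and prove that its gap of $O(\log^{3/2}n)$ is optimal (Theorem 3.2). The lower bound applies to all graphs with a narrow linear layout and to strategies with arbitrary predictions (Theorem 3.3).

We then isolate two conditions on the disturbances under which the rule works (Theorem 4.3). Running it along edge-disjoint spanning trees gives a gap of $O((d/k)\log^{3/2}n)$ on every $k$-edge-connected $d$-regular graph. A matching family of graphs exists for every $k\le d$ (Theorem 4.4).

**Related Literature.** The two-choice process on the complete graph was analyzed in [ABKU99, BCSV06]. The closest work to ours is [BF22], from which we take the view of biased allocations as a flow. Their bound improves on graphs with good cut decompositions. To our knowledge, no $o(\log^2 n)$ upper bound and no $\omega(\log n)$ lower bound was known for the cycle. Exponential potentials are standard in this area [PTW15].

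Our lower bound adapts the triangle construction of Leighton and Shor [LS89] for minimax grid matching. We apply it in the space–time plane, where their exponent $3/4$ enters twice. Our upper bound can be read as an online counterpart of their offline matching theorem. Online and clairvoyant policies for matching on the line are compared in [Kan26].

The nested log-sum-exp recursion in our potential is the one that appears in the Parisi formula. The martingale property of its gradient along the optimal path is known there [AC15, JT16]. The results of [LYCW25] are exact formulas and lower bounds for prediction power. We need an upper bound of the same form, and prove it directly.

## 2 Problem Setting

Let $G$ be a simple $d$-regular graph with $n$ vertices and edge set $E$. The edges $e_1,e_2,\dots$ are independent and uniform in $E$, and ball $t$ must be placed on an endpoint of $e_t$. Let $h_t(v)$ be the number of balls on $v$ after $t$ steps, minus $t/n$, and put
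$$\mathrm{gap}_t=\max_v h_t(v)-\min_v h_t(v).$$

**Definition 2.1 (Strategies).** An *online* strategy places ball $t$ using $e_1,\dots,e_t$ and its own random bits. A strategy with predictor $\theta$ may also use predictions, which can depend on the future edges in any way.

**Definition 2.2 (Prediction power, after [LYCW25]).** For a horizon $T$, let $J^*(\theta)$ be the least value of $\mathbb E[\frac1T\sum_{t\le T}\mathrm{gap}_t]$ achievable with predictor $\theta$. Let $J^*(\mathbf 0)$ be the online optimum. The prediction power of $\theta$ is $J^*(\mathbf 0)-J^*(\theta)$.

We write $\rho(x,y)$ for the cyclic distance on $\mathbb Z_n$. The letters $c$ and $C$ denote positive absolute constants, and $n$ is assumed to exceed an absolute constant.

## 3 The Cycle

Let $L=1+\log_2n$ and $\gamma=A^2\sqrt L$, where $A$ is a large absolute constant. Given $X:\mathbb Z_n\to\mathbb R$, score each ordered pair of distinct points by its slope plus a bonus for its length:
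$$S(x,y)=\frac{X(y)-X(x)}{\rho(x,y)}+\gamma\ln\rho(x,y).$$

**Definition 3.1 (Steepest-arc rule).** The control at a point $y$ is
$$U(y)=\operatorname{sign}\Big(\max_{z\ne y}S(y,z)-\max_{x\ne y}S(x,y)\Big)\in\{-1,0,1\}.$$

Thus $y$ is pushed down if it is the high end of the best-scoring arc that ends at $y$, and up if it is the low end.

On the cycle, take $X(x)=\frac14\sum_{v=1}^x h_t(v)$, so that slopes are proportional to average loads of arcs. A ball arriving at $\{x,x+1\}$ is placed on $x$ with probability $(1+U(x))/2$. This decision takes $O(n)$ arithmetic operations.

**Theorem 3.2.** *On the $n$-cycle:*

*(a) Under the steepest-arc rule, for all $t$ and all $\lambda\ge0$,*
$$\mathbb P\big(\mathrm{gap}_t>C(\log^{3/2}n+\lambda\log^{1/4}n)\big)\le e^{-\lambda}.$$

*(b) For every $T\ge n^5$, with probability at least $1-1/n$, every placement of the balls satisfies $\frac1T\sum_{t\le T}\mathrm{gap}_t\ge c\log^{3/2}n$.*

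Part (a) follows from Theorem 4.3, as shown in Appendix C.1. Part (b) is the case $b=1$, $\kappa=2$ of the next theorem.

### 3.1 Foresight Does Not Change the Order

**Theorem 3.3.** *Suppose that the vertices of $G$ are partitioned into blocks $B_1,\dots,B_N$ of size $b$, where $N$ exceeds an absolute constant. Suppose that at most $\kappa$ edges leave each set $B_1\cup\dots\cup B_i$, where $1\le\kappa\le bd$. For every $T\ge n^5$, with probability at least $1-1/n$, every placement of the balls satisfies*
$$\frac1T\sum_{t\le T}\mathrm{gap}_t\ \ge\ c\,\frac d\kappa\,\log^{3/2}N .$$

The proof, in Appendix A, moves a cut slowly through the blocks so as to collect an excess of arrivals on one side. Only a limited part of this excess can cross the cut. The rest must appear as load.

Since the conclusion covers every placement, $J^*(\theta)\ge cJ^*(\mathbf 0)$ on the cycle for every predictor $\theta$ and every $T\ge n^5$.

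## 4 Controlling the Gap: A General-Purpose Theorem

Consider a system with state $X_t:\mathbb Z_n\to\mathbb R$ and dynamics
$$X_{t+1}=X_t+\varepsilon U_t+W_t,\qquad X_0=0,\qquad 0<\varepsilon\le\tfrac12. \tag{1}$$
Here $U_t$ is the steepest-arc control computed from $X_t$. Let $\mathcal F_t$ be the history before $W_t$ is drawn. The law of $W_t$ may depend on $\mathcal F_t$, subject to two conditions that must hold for all $x,y\in\mathbb Z_n$.

**Condition 4.1.** $\mathbb E[W_t(y)-W_t(x)\mid\mathcal F_t]=0$ and $|W_t(y)-W_t(x)|\le1$.

**Condition 4.2.** $\mathbb E[(W_t(y)-W_t(x))^2\mid\mathcal F_t]\le\varepsilon\rho(x,y)$.

The second condition says that the variance per site is at most the strength of the control. Write $\mathrm{Lip}(X)=\max_x|X(x)-X(x-1)|$ and $\tau=AL^{1/4}$.

**Theorem 4.3.** *Under Conditions 4.1 and 4.2, for every $t$,*
$$\mathbb E\exp\big(\mathrm{Lip}(X_t)/\tau\big)\le\exp\big(8\gamma\ln n/\tau\big).$$

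The proof is in Appendix B. The exponent $3/2$ comes from balancing two requirements. Stage $i$ of the auxiliary search is given a weight $w_i$ that measures how much it smooths. The prediction power of one disturbance is proportional to $\sum_i1/w_i$, so this sum must be small. Smoothing also makes the slope seen by the searcher perform a martingale with steps of size $w_i$. That martingale must stay within the margin $\gamma(i+1)$ provided by the length bonus, which holds if $\sum_i w_i^2/(\gamma(i+1))^2$ is small.

Taking $w_i$ of order $L^{1/4}(i+1)^{3/4}$ meets both requirements with $\gamma$ of order $\sqrt L$. The gap is of the order of the largest bonus, $\gamma\ln n$.

### 4.1 Regular Graphs with Given Edge Connectivity

**Theorem 4.4.**

*(a) Every $k$-edge-connected $d$-regular graph has an online strategy, using polynomially many arithmetic operations per ball, such that for all $t$ and all $\lambda\ge0$,*
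$$\mathbb P\Big(\mathrm{gap}_t>C\,\frac dk\big(\log^{3/2}n+\lambda\log^{1/4}n\big)\Big)\le e^{-\lambda}.$$

*(b) Let $d\ge2$ and $1\le k\le d$, and let $N$ exceed an absolute constant. There is a $k$-edge-connected $d$-regular graph on $n=(d+1)N$ vertices with the following property. For every $T\ge n^5$, with probability at least $1-1/n$, every placement satisfies*
$$\frac1T\sum_{t\le T}\mathrm{gap}_t\ge c\,\frac dk\log^{3/2}N.$$

The two bounds match whenever $d\le n^{1-\Omega(1)}$. The proof is in Appendix C.

## 5 Concluding Remarks

We have determined the optimal gap on the cycle and the optimal worst-case gap in terms of degree and edge connectivity. On the extremal graphs, perfect foresight improves the time-averaged gap by at most a constant factor.

Two questions remain. First, our bound is not optimal for each individual graph, since expanders admit a gap of $O(\log n)$. We do not know whether the online and clairvoyant optima are comparable on every graph, up to an additive $O(\log n)$. Second, the strategy of [BF22] takes $O(\log n)$ time per ball, and it would be useful to attain the optimal gap at that speed.

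# Appendices

## A Proof of Theorem 3.3

### A.1 Moving cuts

For $x\in[0,N]$, define $g_x(v)=\min\{1,(x-i+1)_+\}$ for $v\in B_i$. Then $\|g_x-g_{x'}\|_1=b|x-x'|$. Since $g_x$ is a convex combination of indicators of prefixes,
$$\sum_{\{v,v'\}\in E}|g_x(v)-g_x(v')|\le\kappa.$$

Write $e_t=\{v_t,v_t'\}$ and
$$\xi_t(g)=\tfrac12\big(g(v_t)+g(v_t')\big)-\tfrac1n\textstyle\sum_v g(v).$$
For a fixed $g$, this has mean zero because $G$ is regular. Whichever endpoint receives ball $t$,
$$\langle g,h_t-h_{t-1}\rangle\ge\xi_t(g)-\tfrac12|g(v_t)-g(v_t')|.$$

Let $x:[0,T]\to[0,N]$ be $\nu$-Lipschitz with $x(T)=0$. Apply this inequality to $g_{x(t)}$ and sum by parts, using $h_0=0$ and $\|h_t\|_\infty\le\mathrm{gap}_t$. We obtain
$$b\nu\sum_{t\le T}\mathrm{gap}_t\ \ge\ \underbrace{\sum_{t\le T}\xi_t(g_{x(t)})}_{\mathrm{Gain}(x)}-\underbrace{\frac12\sum_{t\le T}|g_{x(t)}(v_t)-g_{x(t)}(v'_t)|}_{\mathrm{Cross}(x)}. \tag{2}$$
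This holds for every placement and every such path $x$.

### A.2 A family of paths

Set $R=2000$, $\Lambda=\lfloor\log_RN\rfloor$, $c_1=1/12800$, and
$$\eta=N\Big(\frac{2\kappa}{c_1\Lambda|E|}\Big)^2,\qquad \nu=3\eta\sqrt\Lambda,\qquad D_l=2\lceil2/\eta\rceil R^{\Lambda-l}\quad(1\le l\le\Lambda).$$
Since $N\kappa/|E|\le2$, for large $N$ we have
$$\eta N\le\tfrac14,\qquad \eta\le\frac{\kappa}{3|E|},\qquad 4\le\eta D_\Lambda\le5,\qquad D_1\le\Lambda^2n^4.$$
At the cost of a factor of two, assume that $D_1$ divides $T$.

At level $l$, divide $[0,T]$ into $n_l=T/D_l$ segments of length $D_l$. The *tent* on a segment equals $\eta$ times the distance to the nearer end of the segment, and vanishes outside it.

Let $\mathcal P_0$ consist of the zero path. Inductively, each path in $\mathcal P_{l-1}$ is linear on every level-$l$ segment. Call a segment *active* for the path if its slope there has absolute value at most $2\eta\sqrt\Lambda$. Form $\mathcal P_l$ by adding tents on arbitrary sets of active segments.

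All these paths are $\nu$-Lipschitz, vanish at $T$, and take values in $[0,N/8]$. Adding a tent raises the mean square slope on its segment by exactly $\eta^2$. The mean square slope of a path is therefore at most $\Lambda\eta^2$, so at least $3/4$ of its segments are active. Also $|\mathcal P_{l-1}|\le2^{2n_l/R}$.

### A.3 The gain at one level

Fix $x\in\mathcal P_{l-1}$ and an active segment. Let $Y$ be the increase of Gain caused by adding the tent on that segment. It is a sum of independent centered terms $\xi_t(\phi_t)$, where $\phi_t=g_{x(t)+y_t}-g_{x(t)}$ and $y_t$ is the height of the tent. Each term is bounded by $1$ in absolute value.

The function $\phi_t$ takes values in $[0,1]$, has average $y_t/N$, and is fractional on at most two blocks. If $y_t\ge1$, the average of $\phi_t^2$ is thus at least $y_t/(2N)$, and
$$\operatorname{Var}\xi_t(\phi_t)\ge\frac{y_t}{4N}-\frac{y_t^2}{N^2}\ge\frac{y_t}{8N}.$$
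At least $D_l/2$ times in the segment have $y_t\ge\eta D_l/4\ge1$. Hence
$$\sigma^2:=\operatorname{Var}Y\ge\frac{\eta D_l^2}{64N}\ge1.$$
It follows that $\mathbb EY^4\le3\sigma^4+\sigma^2\le4\sigma^4$. Hölder's inequality gives $\mathbb EY_+=\frac12\mathbb E|Y|\ge\sigma/4$, and Cauchy–Schwarz then gives $\mathbb P(Y\ge\sigma/8)\ge1/64$.

Different segments are independent. By the Chernoff bound, at least $n_l/200$ active segments satisfy $Y\ge\sigma/8$, except with probability $e^{-n_l/700}$. By a union bound, this holds simultaneously for all $x\in\mathcal P_{l-1}$, except with probability $e^{-n_l/1400}$. Adding the tents on these segments increases Gain by at least $c_1T\sqrt{\eta/N}$.

### A.4 Completing the proof

Put $\mu=\kappa T/|E|$. Applying Section A.3 at each level produces a path $x\in\mathcal P_\Lambda$ with
$$\mathrm{Gain}(x)\ge c_1\Lambda T\sqrt{\eta/N}=2\mu.$$

For a fixed path, $2\,\mathrm{Cross}$ is a sum of independent $[0,1]$-valued variables with total mean at most $\mu$. So $\mathbb P(\mathrm{Cross}>\mu)\le e^{-\mu/3}$. Moreover $|\mathcal P_\Lambda|\le e^{\eta T/2}\le e^{\mu/6}$. Thus all paths have $\mathrm{Cross}\le\mu$, except with probability $e^{-\mu/6}$.

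Since $n_1\ge n/(2\Lambda^2)$ and $\mu\ge n^3$, the total failure probability is at most $1/n$. On the complementary event, (2) gives
$$\frac1T\sum_{t\le T}\mathrm{gap}_t\ge\frac{\mu}{Tb\nu}=\frac{c_1^2}{24}\,\frac d\kappa\,\Lambda^{3/2}.\qquad\blacksquare$$

## B Proof of Theorem 4.3

### B.1 Proof outline and the auxiliary control problem

We define a potential as the value of a search for a steep arc. Lemma B.1 shows that it dominates the slopes. Lemmas B.2 and B.3 bound its increase under a disturbance. Lemmas B.4 and B.5 show that the rule usually flattens the arc found by the search.

In this appendix, $C$ does not depend on $A$. We fix $A$ at the end and then take $n$ large. All $o(1)$ terms are uniform in the state and the scale.

Put $w_i=AL^{1/4}(i+1)^{3/4}$ and $\tau_i=2^{-i}w_i$, so that $\tau_0=\tau$. With sums over $0\le i\le L-1$,
$$\sum_i\frac1{w_i}\le\frac CA,\qquad\sum_i\frac{w_i^2}{\gamma^2(i+1)^2}\le\frac C{A^2},\qquad \frac{w_i\ln L}{\gamma(i+1)}=o(1),\qquad\tau_{i+l}\le\frac{l+1}{2^l}\tau_i. \tag{3}$$

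Fix a state $X$ and extend it periodically to $\mathbb Z$. Define
$$F(x,y)=\frac{X(y)-X(x)}{\rho(x,y)}+2\gamma\ln\rho(x,y).$$
The bonus here is twice the one used by the rule.

For each scale $j\in\{0,\dots,\lfloor\log_2n\rfloor\}$, write $M=M_j=2^j$ and define $F_j$ on $\mathbb Z^2$ by
$$F_j(x,y)=F(x,y)-\frac{\gamma}{20}\Big|\log_2\frac{\rho(x,y)}M\Big|\qquad\text{if }\frac M8\le\rho(x,y)\le8M.$$
Outside this *window*, set $F_j=-\infty$.

Let $m_i=2^{j-i}$, and let $\varphi_m$ be the density of $N(0,m^2I_2)$. Set $Q_{j+1}=F_j$ and define functions on $\mathbb R^2$ by the backward recursion
$$Q_i(c)=\tau_i\ln\int\varphi_{m_i}(c'-c)\,e^{Q_{i+1}(c')/\tau_i}\,dc',\qquad i=j,\dots,0. \tag{4}$$
For $i=j$, the integral is replaced by a sum over $c'\in\mathbb Z^2$. The functions $Q_0,\dots,Q_j$ are finite, smooth and periodic. We write $Q_0^j$ when the scale needs to be shown. The potential is
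$$\Phi=\sum_j\Phi_j,\qquad\Phi_j=M^{-2}\int_{[0,n)^2}e^{Q^j_0(c)/\tau}\,dc.$$

Recursion (4) is the Bellman equation of a searcher who receives the terminal reward $F_j$. At stage $i$, the searcher pays $\tau_i$ times the relative entropy of its step with respect to $\varphi_{m_i}$. Its optimal trajectory is the following Markov chain, whose law we denote by $\mathbb P_j$:

- The point $c_0\in[0,n)^2$ has density proportional to $e^{Q_0/\tau}$.
- Given $c_i$, the law of $c_{i+1}$ is proportional to the integrand of (4).
- The last point $Z=c_{j+1}$ is a pair in the window.

**Lemma B.1.** *For every $\mathbf z\in\mathbb Z^2$,*
$$e^{F_j(\mathbf z)/\tau}\le e^{16}M^{-2}\int_{\|c-\mathbf z\|_\infty\le M/2}e^{Q_0(c)/\tau}\,dc.$$

*Proof.* We show by backward induction that $Q_i(c)\ge F_j(\mathbf z)-4\sum_{l=i}^j\tau_l$ whenever $\|c-\mathbf z\|_\infty\le m_i/2$. For $i=j$, keep only the term $c'=\mathbf z$ in (4). For $i<j$, keep only the square $\|c'-\mathbf z\|_\infty\le m_i/4$. Its Gaussian mass is at least $e^{-9/16}/(8\pi)\ge e^{-4}$. Finally, $\sum_l\tau_l\le4\tau$ by (3). ∎

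### B.2 Curvature and conditional covariance

Define the curvature $a_i=\tau_i/m_i^2=w_i/(Mm_i)$ and the vectors
$$p_i=\nabla Q_i(c_i),\qquad q_i=a_i(c_{i+1}-c_i),\qquad0\le i\le j.$$
By convention, $a_{-1}=0$, $\tau_{-1}=\tau$ and $p_{-1}=q_{-1}=0$. Note that $a_{i-1}\le a_i/2$ and $\tau_{i-1}\le2\tau_i$. Differentiating (4) gives
$$p_i=\mathbb E_j[q_i\mid c_i],\qquad\nabla^2Q_i(c_i)=-a_iI+\tau_i^{-1}\operatorname{Cov}_j(q_i\mid c_i). \tag{5}$$

Below, $\|\cdot\|$ is the $L^2(\mathbb P_j)$ norm.

**Lemma B.2.** *The sequence $(p_i)$ is a martingale. Each of $\|p_i-q_{i-1}\|$, $\|q_i-p_i\|$ and $\|p_i-p_{i-1}\|$ is at most $5w_i/M$. Moreover,*
$$\|Z-\mathbb E_j[Z\mid c_i]\|\le20m_i,\qquad\|Z-c_0\|\le30M.$$

*Proof.* Given $c_{i-1}$, the point $c_i$ has density proportional to $e^{H/\tau_{i-1}}$, where
$$H(c)=Q_i(c)-\tfrac12a_{i-1}|c-c_{i-1}|^2 .$$
For $i=0$, this is a density on the torus. We have $\nabla H(c_i)=p_i-q_{i-1}$.

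Integration by parts shows that, under this density, $\nabla H$ has mean zero and $\mathbb E|\nabla H|^2=-\tau_{i-1}\mathbb E\,\Delta H$. The first identity and (5) give the martingale property. The second and (5) give
$$\frac{\|p_i-q_{i-1}\|^2}{\tau_{i-1}}+\frac{\|q_i-p_i\|^2}{\tau_i}=2(a_{i-1}+a_i)\le3a_i.$$
Since $a_i\tau_i=w_i^2/M^2$, both norms on the left are at most $\sqrt6\,w_i/M$. The triangle inequality then bounds $\|p_i-p_{i-1}\|$.

Next,
$$Z-c_i-p_i\sum_{l=i}^j\frac1{a_l}=\sum_{l=i}^j\frac{q_l-p_i}{a_l}.$$
The right side has norm at most $\sum_{l\ge i}5(l-i+1)m_l\le20m_i$. The quantity subtracted from $Z$ on the left is a function of $c_i$, so the first displayed bound of the lemma follows. For the second, take $i=0$ and use $\|p_0\|\sum_l1/a_l\le10M$. ∎

### B.3 The prediction power of one disturbance

Suppose that the reward $F_j$ is changed by a function $\delta$ on the window. A searcher who ignores this change collects an extra $\mathbb E_j\delta(Z)$. An informed searcher can gain more. The next lemma bounds this further gain by a sum of weighted conditional variances, in the form of [LYCW25].

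**Lemma B.3.** *Suppose that $|\delta|\le\bar\delta:=16/M$, and let $\Phi_j'$ be the potential for the reward $F_j+\delta$. Then*
$$\frac{\Phi_j'}{\Phi_j}\le1+\frac1\tau\Big(\mathbb E_j\delta(Z)+\frac2\tau\mathbb E_j\delta(Z)^2+8\sum_{i=0}^j\frac1{\tau_i}\mathbb E_j\operatorname{Var}_j(\delta(Z)\mid c_i)\Big).$$

*Proof.* Let $\delta_i$ be the change in $Q_i$, evaluated at $c_i$. Then $\delta_{j+1}=\delta(Z)$ and
$$\delta_i=\tau_i\ln\mathbb E_j[e^{\delta_{i+1}/\tau_i}\mid c_i].$$
Thus $|\delta_i|\le\bar\delta$. By Jensen's inequality, $R_i:=\delta_i-\mathbb E_j[\delta(Z)\mid c_i]$ lies in $[0,2\bar\delta]$, and $R_{j+1}=0$.

For large $n$, we have $\sum_i4\bar\delta/\tau_i\le128/w_0\le\ln2$. Using $e^x\le1+x+x^2$ for $|x|\le1$, we get
$$\delta_i\le\mathbb E_j[\delta_{i+1}\mid c_i]+\tau_i^{-1}\operatorname{Var}_j(\delta_{i+1}\mid c_i).$$
The law of total variance and the bound $R_{i+1}^2\le2\bar\delta R_{i+1}$ give
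$$\operatorname{Var}_j(\delta_{i+1}\mid c_i)\le2\operatorname{Var}_j(\delta(Z)\mid c_i)+4\bar\delta\,\mathbb E_j[R_{i+1}\mid c_i].$$
Therefore
$$\mathbb E_jR_i\le\Big(1+\frac{4\bar\delta}{\tau_i}\Big)\mathbb E_jR_{i+1}+\frac2{\tau_i}\mathbb E_j\operatorname{Var}_j(\delta(Z)\mid c_i).$$
Iterating, $\mathbb E_jR_0\le4\sum_i\tau_i^{-1}\mathbb E_j\operatorname{Var}_j(\delta(Z)\mid c_i)$.

Finally,
$$\Phi'_j/\Phi_j=\mathbb E_je^{\delta_0/\tau}\le1+\mathbb E_j\delta_0/\tau+\mathbb E_j\delta_0^2/\tau^2.$$
Substitute $\mathbb E_j\delta_0=\mathbb E_j\delta(Z)+\mathbb E_jR_0$ and $\mathbb E_j\delta_0^2\le2\mathbb E_j\delta(Z)^2+4\bar\delta\,\mathbb E_jR_0$, and use $4\bar\delta\le\tau$. ∎

### B.4 The search usually ends at a robust local maximum

Call a trajectory at scale $j$ *good* if it has the following five properties.

**(G1)** $\|Z-c_0\|_\infty\le LM$.

**(G2)** $F_j(Z)\ge Q_0(c_0)-\gamma/200$.

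**(G3)** For both coordinate vectors $\mathbf e$ and all integers $r$ with $1\le|r|\le M$,
$$F_j(Z+r\mathbf e)-F_j(Z)\le\frac\gamma{50}\,\frac{|r|}M\Big(1+\log_2\frac M{|r|}\Big).$$

**(G4)** For every scale $j'$ and every $\mathbf z\in\mathbb Z^2$ with $\|\mathbf z-c_0\|_\infty\le(L+6)\max(M,M_{j'})$,
$$F_{j'}(\mathbf z)\le Q_0(c_0)+\frac{\gamma}{200}(1+|j-j'|).$$

**(G5)** $Q_0(c_0)\ge7\gamma\ln n$.

Put $\Psi=\sum_j\Phi_j/M_j$ and $\Phi_*=2n^2\exp(7\gamma\ln n/\tau)$.

**Lemma B.4.** *For every state,*
$$\sum_j\frac{\Phi_j}{M_j}\,\mathbb P_j(\text{not good})\le\Big(\frac C{A^2}+o(1)\Big)\Psi+\Phi_*.$$

*Proof.* Let $\lambda=3\ln L$. We treat the five properties in turn.

*Property (G1).* This fails with probability $O(L^{-2})$, by Lemma B.2.

*Property (G2).* By (4),
$$\mathbb E_j\big[e^{(Q_i(c_i)-Q_{i+1}(c_{i+1}))/\tau_i}\mid c_i\big]\le2.$$
The factor $2$ accounts for the lattice sum of $\varphi_1$ at the last stage. By Markov's inequality and a union bound, except with probability $2Le^{-\lambda}$,
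$$Q_0(c_0)-F_j(Z)\le\lambda\sum_i\tau_i\le4\lambda\tau\le\gamma/200.$$

*Property (G3).* We use the Hájek–Rényi–Chow inequality [Cho60]: a square-integrable martingale with $p_{-1}=0$ and nondecreasing thresholds $b_i>0$ satisfies
$$\mathbb P(\exists i:|p_i|\ge b_i)\le\sum_i\|p_i-p_{i-1}\|^2/b_i^2.$$
Take $b_i=\gamma(i+1)/(200M)$, and apply Chebyshev's inequality to each $p_i-q_{i-1}$ with the same threshold. By Lemma B.2 and (3), except with probability $C/A^2$,
$$|q_{i-1}|\le\frac{\gamma(i+1)}{100M}\qquad\text{for all }0\le i\le j. \tag{6}$$

Now fix $\mathbf e$ and $i$, and put $q=q_{i-1}\cdot\mathbf e$. For $i\le l\le j+1$, define
$$D_l(r)=Q_l(c_l+r\mathbf e)-Q_l(c_l),\qquad\Delta_l=\sup_{|r|\le m_i}\big(D_l(r)-rq\big).$$
For $l=j+1$, only integer values of $r$ are used. We need three facts.

1. Translating the density of $c_i$ shows that $\mathbb E_j\exp\big((D_i(r)-rq-a_{i-1}r^2/2)/\tau_{i-1}\big)=1$.
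2. Translating the variable in (4) shows that, for integer $r$ and $l\le j$, we have $\mathbb E_j\exp\big((D_{l+1}(r)-D_l(r))/\tau_l\big)\le1$.
3. By (5), $D_l''\ge-a_l$ for $l\le j$. So on an interval of length $m_l$, the function $D_l(r)-rq$ exceeds its larger endpoint value by at most $\tau_l/8$.

Apply fact 1 at $r=\pm m_i$, and then fact 3. Except with probability $2e^{-\lambda}$, this gives $\Delta_i\le(2\lambda+1)\tau_i$.

For $i\le l\le j$, apply fact 2 at all multiples of $m_{l+1}$ in $[-m_i,m_i]$, where $m_{j+1}:=1$. There are at most $2^{l-i+3}$ such points. If $l<j$, interpolate between them with fact 3. Except with probability $e^{-\lambda}$, we get
$$\Delta_{l+1}\le\Delta_l+(\lambda+l-i+4)\tau_l.$$
Summing with (3) gives $\Delta_{j+1}\le C\lambda\tau_i$. This holds for all $\mathbf e$ and $i$ at once, except with probability $O(L^2e^{-\lambda})=o(1)$.

Given an integer $r$ with $1\le|r|\le M$, choose $i$ with $m_i/2<|r|\le m_i$. Then $\tau_i\le2w_i|r|/M$ and $i\le\log_2(M/|r|)$. By (6) and (3),
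$$D_{j+1}(r)\le\frac{|r|}M\Big(\frac{\gamma(i+1)}{100}+2C\lambda w_i\Big)\le\frac{|r|}M\cdot\frac{\gamma(i+1)}{50}.$$
This is (G3).

*Property (G4).* Put $\omega=\gamma/(200\tau)=AL^{1/4}/200$ and $\bar M=\max(M,M_{j'})$. If (G4) fails at $c_0=c$ because of scale $j'$, then Lemma B.1 gives
$$e^{Q_0^j(c)/\tau}\le e^{16-\omega(1+|j-j'|)}M_{j'}^{-2}\int_{\|c'-c\|_\infty\le(L+7)\bar M}e^{Q_0^{j'}(c')/\tau}\,dc'.$$
Multiply by $M^{-3}$, integrate over the failing points $c\in[0,n)^2$, and use periodicity. Since $\bar M^2/M^3\le8^{|j-j'|}/M_{j'}$,
$$\sum_j\frac{\Phi_j}{M_j}\mathbb P_j(\text{(G4) fails})\le CL^2e^{-\omega}\sum_{j,j'}(8e^{-\omega})^{|j-j'|}\frac{\Phi_{j'}}{M_{j'}}=o(1)\Psi.$$

*Property (G5).* Its failure contributes at most $\sum_jM_j^{-3}n^2e^{7\gamma\ln n/\tau}\le\Phi_*$. ∎

### B.5 The rule flattens a good pair

**Lemma B.5.** *If the trajectory is good and $Z=(x,y)$, then $U(y)=-1$ and $U(x)=1$.*

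*Proof.* Write $\ell=\rho(x,y)$ and $s=(X(y)-X(x))/\ell$. By (G2) and (G5), $F(x,y)\ge6\gamma\ln n$, so $s\ge4\gamma\ln n$. By (G1), (G2) and (G4),
$$F_{j'}(\mathbf z)\le F_j(Z)+\frac\gamma{100}(1+|j-j'|)\qquad\text{if }\|\mathbf z-Z\|_\infty\le6\max(M,M_{j'}). \tag{7}$$

First apply (7) with $\mathbf z=Z$ and $j'=\lfloor\log_2\ell\rfloor$. Here $|j-j'|\le3$, so
$$\tfrac\gamma{20}\big(|\log_2(\ell/M)|-1\big)\le\tfrac{4\gamma}{100}.$$
Hence $M/4\le\ell\le4M$.

Suppose that $U(y)\ne-1$. Then some $z\ne y$ has $S(y,z)\ge S(x,y)$. With $\alpha=\rho(y,z)/\ell\le n$, this says
$$X(z)-X(y)\ge\alpha\ell(s-\gamma\ln\alpha)>0.$$
In particular $z\ne x$. Put $\beta=\rho(x,z)/\ell$, so that $\beta\le1+\alpha$, and put
$$\bar s=s-\gamma\frac{\alpha\ln\alpha}{1+\alpha}\ge3\gamma.$$
The slope of the pair $(x,z)$ is at least
$$\bar s\,\frac{1+\alpha}\beta\ \ge\ \bar s+3\gamma\ln\frac{1+\alpha}\beta.$$
Consequently,
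$$F(x,z)-F(x,y)\ge\gamma\Big(2\ln(1+\alpha)-\frac{\alpha\ln\alpha}{1+\alpha}+\ln\frac{1+\alpha}\beta\Big). \tag{8}$$
Represent $z$ by an integer with $|z-y|=\rho(y,z)$. There are two cases.

*Case $\alpha\le1/4$.* The right side of (8) is at least $\frac12\gamma\alpha\ln(e/\alpha)$. On the other hand, $(x,z)$ lies in the window, $|z-y|\le M$, and $|\log_2\beta|\le2\alpha$. By (G3), the left side is at most
$$\frac{4\gamma\alpha}{50}\Big(3+\log_2\frac1\alpha\Big)+\frac{\gamma\alpha}{10}\le0.34\,\gamma\alpha\ln\frac e\alpha.$$
This is a contradiction.

*Case $\alpha>1/4$.* Since $\frac{\alpha\ln\alpha}{1+\alpha}\le\ln(1+\alpha)$, the right side of (8) is at least
$$\gamma\max\{\ln(5/4),|\ln\beta|\}\ge0.18\,\gamma(1+|\ln\beta|).$$
Take $j'=\lfloor\log_2\rho(x,z)\rfloor$. Then
$$F_{j'}(x,z)-F_j(Z)\ge0.13\,\gamma(1+|\ln\beta|).$$
We also have $1+|j-j'|\le4(1+|\ln\beta|)$ and $|z-y|\le4M+2M_{j'}$. This contradicts (7).

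Thus $U(y)=-1$. Replacing $X$ by $-X$ and exchanging the two coordinates gives $U(x)=1$. ∎

### B.6 Completing the proof

Condition on $\mathcal F_t$ and write $Y=\varepsilon U_t+W_t$. Let $\mathbb E_W$ denote the expectation over $W_t$. The step (1) changes each $F_j$ by
$$\delta(x,y)=\frac{Y(y)-Y(x)}{\rho(x,y)},$$
and $|\delta|\le16/M$ on the window.

Conditions 4.1 and 4.2 imply $\mathbb E_W(Y(y)-Y(x))^2\le3\varepsilon\rho(x,y)$. For pairs $\mathbf z,\mathbf z'$ in the window, it follows that
$$\mathbb E_W\delta(\mathbf z)^2\le\frac{C\varepsilon}M,\qquad\mathbb E_W\big(\delta(\mathbf z)-\delta(\mathbf z')\big)^2\le\frac{C\varepsilon\|\mathbf z-\mathbf z'\|_1}{M^2}. \tag{9}$$
For the second bound, change the numerator and the denominator of $\delta$ separately. The two denominators are at least $M/8$ and differ by at most $\min\{\|\mathbf z-\mathbf z'\|_1,8M\}$.

Let $Z'$ be a conditionally independent copy of $Z$ given $c_i$. Lemma B.2 gives $\mathbb E_j\|Z-Z'\|_1\le Cm_i$, so (9) yields
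$$\mathbb E_W\mathbb E_j\operatorname{Var}_j(\delta(Z)\mid c_i)\le C\varepsilon m_i/M^2.$$
Since $\tau_i=w_im_i/M$, the last two terms in the parentheses of Lemma B.3 have total expectation at most
$$\frac{C\varepsilon}M\sum_i\frac1{w_i}\le\frac{C\varepsilon}{AM}.$$

For the first term, $\mathbb E_W\delta(x,y)=\varepsilon(U_t(y)-U_t(x))/\rho(x,y)$. This is always at most $16\varepsilon/M$. On a good trajectory it is at most $-\varepsilon/(4M)$, by Lemma B.5. Combining these bounds with Lemmas B.3 and B.4,
$$\mathbb E_W\Phi(X_{t+1})-\Phi(X_t)\le\frac\varepsilon\tau\Big[\Big(-\frac14+\frac CA+o(1)\Big)\Psi+17\Phi_*\Big].$$

Fix $A$, and then take $n$ large, so that the coefficient of $\Psi$ is at most $-1/8$. Since $\Psi\ge\Phi/n$,
$$\mathbb E\Phi(X_{t+1})\le\Big(1-\frac\varepsilon{8\tau n}\Big)\mathbb E\Phi(X_t)+\frac{17\varepsilon}\tau\Phi_*.$$
At $X_0=0$ we have $Q_0\le2\gamma\ln n+\tau\ln2$, so $\Phi(X_0)\le2\Phi_*$. By induction, $\mathbb E\Phi(X_t)\le136n\Phi_*$ for all $t$.

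Finally, apply Lemma B.1 at scale $j=0$ to a pair of adjacent points. It gives $e^{\mathrm{Lip}(X)/\tau}\le e^{16}\Phi(X)$. As $\gamma/\tau\to\infty$, we conclude that
$$\mathbb Ee^{\mathrm{Lip}(X_t)/\tau}\le Cn^3e^{7\gamma\ln n/\tau}\le e^{8\gamma\ln n/\tau}.\qquad\blacksquare$$

## C Proofs for Graphical Allocation

Let $\pi_t(v)$ be the probability, given the past, that the next ball is placed on $v$. Let $\zeta_t$ be the indicator vector of the vertex that receives this ball, minus $\pi_t$. The entries of $\zeta_t$ sum to zero, and $\pi_t(v)\le d/|E|=2/n$. Hence, for every vertex set $B$,
$$\mathbb E[\zeta_t(B)\mid\mathcal F_t]=0,\qquad|\zeta_t(B)|\le1,\qquad\mathbb E[\zeta_t(B)^2\mid\mathcal F_t]\le2|B|/n. \tag{10}$$

### C.1 Proof of Theorem 3.2(a)

On the cycle, $\pi_t(x)=1/n+(U_t(x)-U_t(x-1))/(2n)$. Up to adding a constant function, which affects neither the rule nor the slopes, the scaled prefix sums follow (1) with
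$$\varepsilon=\frac1{8n},\qquad W_t(x)=\frac14\zeta_t(\{1,\dots,x\}).$$
Applying (10) to the shorter arc between two points verifies Conditions 4.1 and 4.2. Since $\mathrm{gap}_t\le8\,\mathrm{Lip}(X_t)$, the claim follows from Theorem 4.3 and Markov's inequality. ∎

### C.2 Proof of Theorem 4.4(a)

Every $2K$-edge-connected graph has $K$ edge-disjoint spanning trees [NW61, Tut61]. So $G$ has $K=\max\{1,\lfloor k/2\rfloor\}\ge k/3$ such trees.

For tree $r$, list the vertices in depth-first order as $v^r_1,\dots,v^r_n$, with indices in $\mathbb Z_n$. The $n$ tree paths from $v_x^r$ to $v_{x+1}^r$ together use each tree edge exactly twice.

The strategy keeps one state $X^r_t$ per tree, starting at zero, and computes the steepest-arc control $U^r_t$ from it. For every $r$ and $x$, it routes a flow of value $-U_t^r(x)/2$ along the path from $v_x^r$ to $v_{x+1}^r$. Fix an orientation of each edge $e$, and let $f_e\in[-1,1]$ be the resulting net flow on it. A ball arriving at $e$ is placed on its head with probability $(1+f_e)/2$.

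If $x_r$ is the position of a vertex $v$ in the $r$th order, then
$$\pi_t(v)=\frac1n+\frac1{4|E|}\sum_r\big(U_t^r(x_r)-U_t^r(x_r-1)\big).$$

Set $\Gamma=4d/K^2$. Update each state by (1), with
$$\varepsilon=\frac1{4|E|\Gamma}=\frac{K^2}{8nd^2},\qquad W_t^r(x)=\frac1{K\Gamma}\,\zeta_t(\{v_1^r,\dots,v_x^r\}).$$
By (10), the differences of $W_t^r$ are centered and bounded by $K/(4d)\le1$. Their conditional variance is at most $2\rho(x,y)/(nK^2\Gamma^2)=\varepsilon\rho(x,y)$. Both conditions therefore hold for every tree.

Induction on $t$ gives
$$h_t(v)=\Gamma\sum_r\big(X_t^r(x_r)-X_t^r(x_r-1)\big).$$
Hence
$$\mathrm{gap}_t\le\frac{8d}K\cdot\frac1K\sum_r\mathrm{Lip}(X_t^r).$$
By convexity of the exponential, the average over the trees satisfies the moment bound of Theorem 4.3. Markov's inequality completes the proof. ∎

### C.3 Proof of Theorem 4.4(b)

Arrange $N$ copies of $K_{d+1}$ in a ring. From copy $i$, delete a matching $\{u_i^r,v_i^r\}$, $1\le r\le\lceil k/2\rceil$. Then add the *ring edges* $\{v_i^r,u_{i+1}^r\}$. The resulting graph is simple and $d$-regular.

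To check its connectivity, consider a cut. If it splits no copy, it contains at least $2\lceil k/2\rceil\ge k$ ring edges. A split copy whose smaller side has $s$ vertices contributes at least $s(d+1-s)-s\ge d-1$ edges. So the cut has at least $d$ edges if it splits two copies, or if it splits one copy and contains a ring edge.

In the remaining case, exactly one copy is split and no ring edge is cut. All endpoints of deleted edges then lie on the same side, so the cut has $s(d+1-s)\ge d$ edges. The graph is therefore $k$-edge-connected.

The copies form blocks of size $b=d+1$, and each prefix is left by at most $\kappa=2\lceil k/2\rceil\le\min\{2k,bd\}$ edges. Theorem 3.3 gives the claim. ∎
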